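\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Av}{\operatorname*{Av}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem*{tthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\title[Smoothness in the Fermi--Ulam model]{Smoothness of the wall in the
Fermi--Ulam model:\\ the Sobolev threshold is $7/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The critical Sobolev exponent is determined for Ulam's problem of a ball
bouncing between a fixed wall and a periodically moving one. If the motion of
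the wall is in $H^s$ with $s>7/2$, every orbit has bounded speed. For
$5/2<s<7/2$ a generic wall in $H^s$ has an orbit whose speed tends to
infinity, and so does a generic wall in $C^r$, $2\le r<3$. The first result is
obtained by adding the frequency bands of the wall one at a time, with a gain
of half a derivative from averaging over the rotation number. The second rests
on a random perturbation that destroys all invariant curves above a fixed
speed, without any closeness to an integrable system.
\end{abstract}

\maketitle

\section{Introduction}

Let a ball move freely between a wall at $x=0$ and a wall at $x=\ell(t)$,
with elastic reflections. Throughout, $\ell$ is a positive function on
$\T=\R/\Z$. If the ball leaves the moving wall at time $t$ with speed
$v>\|\dot\ell\|_\infty$, the corresponding data $(t',v')=F(t,v)$ at the next
collision are given by
\begin{equation}\label{map}
  v\,(t'-t)=\ell(t)+\ell(t'),\qquad v'=v-2\dot\ell(t').
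\end{equation}
Ulam \cite{U} proposed this as a model of Fermi's acceleration mechanism
\cite{Fe}. The basic question is whether the speed can grow without bound.

For smooth walls it cannot, by work of Pustyl'nikov \cite{P}, R.~Douady
\cite{D} and Laederich and Levi \cite{LL}. The reason is that $F$ has
invariant curves at arbitrarily high speeds. These are found by means of the
twist theorem, which in Herman's sharp form \cite{H2} requires three
derivatives of the map, hence four of $\ell$. In the other direction,
unbounded orbits were found by Zharnitsky \cite{Z} for continuous walls, and
by De Simoi and Dolgopyat \cite{DD} for walls whose velocity has a jump.

This leaves open how smooth the wall must be to prevent acceleration. In the
scale of Sobolev spaces $H^s(\T)$ the answer is as follows.

\begin{tthm}
If $\ell\in H^s(\T)$ with $s>7/2$, then the speed is bounded on every orbit.

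If $5/2<s<7/2$, then for a residual set of positive $\ell\in H^s(\T)$ there is
an orbit $(t_n,v_n)_{n\ge0}$ of $F$ with $v_n\to\infty$.
\end{tthm}

Since the spaces are nested, accelerating walls exist in $H^s$ for every
$s<7/2$. The restriction $s>5/2$ only serves to have $\ell\in C^2$.

\subsection{Invariant curves}
An \emph{invariant curve} will mean the graph $v=\nu(t)$ of a Lipschitz
function on $\T$ that $F$ maps onto itself. The two halves of the theorem are
derived from the next two results.

\begin{prop}\label{kam-prop}
Let $\ell\in H^s(\T)$, $s>7/2$. As $\eps\to0$, all $\omega\in[\eps,2\eps]$
outside a set of measure $o(\eps)$ are rotation numbers of invariant curves on
which, uniformly,
\begin{equation}\label{adiab}
  \omega\, v\,\ell(t)=2\Bigl(\int_0^1\ell^{-2}\Bigr)^{-1}+o(1).
\end{equation}
\end{prop}

\begin{prop}\label{des-prop}
Let $\ell^*\in C^2(\T)$ be positive and $5/2<s<7/2$. There are walls
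$\ell\ge\ell^*$, with $\|\ell-\ell^*\|_{H^s}$ arbitrarily small, that have no
invariant curve in the region $v\ge10\|\ell\|_{C^1}$.
\end{prop}

They also yield perpetual adiabatic invariance, and a result for the H\"older
classes:

\begin{cor}\label{cor}
If $\ell\in H^s$ with $s>7/2$, in particular if $\ell\in C^r$ with $r>7/2$,
then $v_n\ell(t_n)/(v_0\ell(t_0))\to1$ as $v_0\to\infty$, uniformly in
$n\in\Z$ and $t_0$. For $2\le r<3$, a residual set of positive
$\ell\in C^r(\T)$ has an orbit with $v_n\to\infty$.
\end{cor}

\subsection{About the proofs}
The exponent can be guessed from Chirikov's overlap criterion \cite{Ch}. A
resonance $p/q$ has width proportional to $|\hat\ell(q)|^{1/2}$, and
$\sum q\,|\hat\ell(q)|^{1/2}$ converges for all $\ell\in H^s$ exactly when
$s>7/2$. This is only a heuristic, because the relevant Fourier coefficients
are those of $\ell\circ h_\omega$, where the conjugacy $h_\omega$ depends on
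the rotation number. Proposition~\ref{av-prop} below shows that the resonant
coefficients nevertheless have the expected size on average.

For Proposition~\ref{des-prop} the difficulty is that \emph{all} curves must
disappear. A perturbation that removes them in one range of speeds leaves a
non-integrable system in the next range, so no normal form is available.
Instead, bumps are placed at random on all scales. They force a
self-improving inequality for the semi-conjugacy of any surviving curve, cf.\
\eqref{key}, and this inequality turns out to be impossible.

\begin{rem}
The iteration in Section~\ref{kam-sect} uses Moser's method of analytic
approximation \cite{Mo}, in a Lagrangian setting as in \cite{SZ}, and small
divisors are summed as in \cite{R}. The averaging is similar in spirit to
Wegner's estimate \cite{W}.

Takens \cite{T} and Herman \cite{H1} destroyed the invariant curves of an
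\emph{integrable} twist map by perturbations that are small in $C^1$ and in
$C^{2-\epsilon}$, respectively. For general twist maps, Mather \cite{Ma}
destroyed the curve with one given Liouville rotation number; see also
\cite{CC}. The idea of raising the action inside the gaps of a minimiser is
his. Criteria for the breaking of curves of the map \eqref{map} are given in
\cite{LM}.
\end{rem}

\section{The collision map and its action}

In this section $\ell\in C^2$ and $b=\|\dot\ell\|_\infty$. For $t<t'$ put
\[
  w(t,t')=\frac{\ell(t)+\ell(t')}{t'-t},\qquad
  G(t,t')=\frac{(\ell(t)+\ell(t'))^2}{2(t'-t)} .
\]
Wherever $w>b$, it increases with $t$ and decreases with $t'$. One has
\begin{gather}
  \partial_1G=w\dot\ell(t)+\tfrac12w^2,\qquad
  \partial_2G=w\dot\ell(t')-\tfrac12w^2,\label{G1}\\
  \partial_1\partial_2G=-(w+\dot\ell(t))(w-\dot\ell(t'))/(t'-t).\label{G12}
\end{gather}
So for an increasing sequence $(t_i)$ with speeds $v_i=w(t_i,t_{i+1})$,
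\begin{equation}\label{EL}
  \partial_2G(t_{i-1},t_i)+\partial_1G(t_i,t_{i+1})
  =\tfrac12(v_i+v_{i-1})\bigl(v_i-v_{i-1}+2\dot\ell(t_i)\bigr).
\end{equation}
Thus at high speeds $F$ is an exact area-preserving $C^1$ twist map in the
coordinates $(t,-\partial_1G)$, with generating function $G$.

If $|v_i-v_{i-1}|\le 2b$ for all $i$, then
$|\log(v_{i\pm1}/v_i)|\le C(t_{i+1}-t_i)$ whenever $v_i$ is large. For such
sequences this gives:
\begin{equation}\label{dist}
\begin{minipage}{0.8\textwidth}
on a segment of duration at most $3$ that contains one sufficiently large
speed, all speeds are comparable.
\end{minipage}
\end{equation}

A \emph{configuration of type $(p,q)$} is a strictly increasing sequence with
$t_{i+q}=t_i+p$. Its action is $\sum_{i=0}^{q-1}G(t_i,t_{i+1})$. Since
$G\to\infty$ on the diagonal, \emph{minimisers} of the action exist, and they
make \eqref{EL} vanish. The \emph{excess} of a configuration is its action
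minus the minimum for its type.

\begin{lem}\label{Q-lem}
Let the graph of $\nu\ge10\|\ell\|_{C^1}$ be an invariant curve, and let
$T\colon\R\to\R$ be the induced map $t\mapsto t'$.
\begin{enumerate}
\item[(a)] If all $|t_{i+1}-Tt_i|$ are small enough, the excess of a
configuration is at most $C\sum_{i=0}^{q-1}(t_{i+1}-Tt_i)^2$.
\item[(b)] For a minimiser, $t_{i+1}-Tt_i$ has the same sign for all $i$.
\end{enumerate}
The constants do not depend on $(p,q)$.
\end{lem}

\begin{proof}
The map $T$ is increasing and bi-Lipschitz, and $0<Tt-t\le1/5$. Let $S$ be a
primitive of $\partial_2G(T^{-1}t,t)=-\partial_1G(t,Tt)$. Then
$G(t,Tt)-S(Tt)+S(t)$ has derivative zero, so it is a constant $c$. Put
$Q(t,t')=G(t,t')-S(t')+S(t)-c$. The action equals $\sum Q(t_i,t_{i+1})$ up to
a constant depending on the type. With $\nu^+=\nu(t)$ and
$\nu^-=\nu(T^{-1}t')$, formula \eqref{G1} gives
\[
  \partial_1Q=(w-\nu^+)\bigl(\tfrac{w+\nu^+}2+\dot\ell(t)\bigr),\qquad
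  \partial_2Q=(\nu^--w)\bigl(\tfrac{w+\nu^-}2-\dot\ell(t')\bigr).
\]
The second factors are positive, so $-\partial_1Q$ and $\partial_2Q$ both have
the sign of $t'-Tt$, for all $t<t'$. Hence $Q\ge0$, and $Q\le C(t'-Tt)^2$ near
the graph of $T$. This proves (a). Part (b) follows from the equation
$\partial_2Q(t_{i-1},t_i)+\partial_1Q(t_i,t_{i+1})=0$.
\end{proof}

Birkhoff's theorem will be used in the following form, cf.\ \cite{B},
\cite[Ch.~I]{H1} and \cite{MF}. Suppose an exact area-preserving $C^1$ twist
map has no orbit passing from below to above the closed annulus between two
disjoint graphs. Then this annulus contains an invariant Lipschitz graph. Only
the map near the annulus matters, since it can be extended from there to the
whole cylinder.

The next lemma is of a familiar type. As the end $v=\infty$ has finite twist
and infinite area, a proof is included. It uses Angenent's method of sub- and
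supersolutions \cite{A}.

\begin{lem}\label{esc-lem}
If there is no invariant curve above some speed, then $F$ has an orbit with
$v_n\to\infty$.
\end{lem}

\begin{proof}
Let $\bar w=\max(w,b+1)$. For strictly increasing sequences $(t_i)_{i\ge0}$
put
\[
  E_i=\bar w(t_i,t_{i+1})-\bar w(t_{i-1},t_i)+2\dot\ell(t_i),\qquad i\ge1 .
\]
This is non-increasing in $t_{i\pm1}$. Call the sequence a subsolution if all
$E_i\le0$, and a supersolution if all $E_i\ge0$.

First we construct a subsolution $(u_i)$ with $u_i\to\infty$ and
$u_{i+1}-u_i\to0$. Let $V_k=V_0+k$, with $V_0$ and $A$ large. By Birkhoff's
theorem there is, for each $k$, an orbit segment that starts at a speed in
$[V_k-2b,V_k]$, never gets slower than $V_k-2b$, and ends above $AV_{k+1}$.
Translate segment $k+1$ by an integer so that it starts at a time $t^*$ lying
between one and two units after the end of segment $k$. Continue segment $k$
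until $t_{n+1}\le t^*<t_{n+2}$, and lower the speed at $t_n$ to $w(t_n,t^*)$.
By \eqref{dist} the speed after the collision at $t^*$ still exceeds
$V_{k+1}$, so it can be lowered to the initial speed of segment $k+1$. The
concatenation is the desired $(u_i)$.

For large $q$, a minimiser of type $(1,q)$ has only large speeds by
\eqref{dist}, so it satisfies $E_i=0$. An integer translate of it lies above
$(u_i)$. Let $(t_i)$ be the infimum of all supersolutions above $(u_i)$; then
$t_i/i\to0$.

The minimum of two supersolutions is a supersolution, so $(t_i)$ is a
decreasing limit of supersolutions. If one step collapsed in this limit, so
would all later ones, because $E_i\ge0$. That contradicts
$t_i\ge u_i\to\infty$. Hence $(t_i)$ is a supersolution. If some $E_i>0$, then
$t_i>u_i$ by monotonicity, and $t_i$ could be lowered slightly. So all
$E_i=0$.

Given $q$, choose $k$ such that $t_{k+q}\le t_k+1$, and so large that
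$u_{i+q}\le u_i+1$ for $i\ge k$. Replacing $t_{i+q}$ by $\min(t_{i+q},t_i+1)$
for all $i\ge k$ gives a supersolution above $(u_i)$. Therefore
$t_{i+q}\le t_i+1$ for $i\ge k$, and by \eqref{dist} the speeds from $k$ on
are at least $cq$, with $c>0$ independent of $q$. So they tend to infinity,
and a tail of $(t_i)$ is an orbit of $F$.
\end{proof}

\section{Invariant curves above the threshold}\label{kam-sect}

Write $e(x)=e^{2\pi ix}$, and let $\|x\|$ be the distance from $x$ to $\Z$.
After decreasing $s$, we may assume $s=\frac72+12\lambda$ with
$0<\lambda\le\frac1{100}$.

\subsection{The inductive hypothesis}
Let $m$ be a large integer, to be fixed in terms of $\ell$ and $\lambda$. Put
$M=m^{1/(2+5\lambda)}$ and $\eta=1/(100m^2)$, and assume $M\ge8/\lambda$. For
$j\ge0$ let
\begin{gather*}
  K_j=M^j/\eps,\qquad \rho_j=K_j^{-1},\qquad \delta_j=K_j^{-2-5\lambda},\\
  N_j=K_j^{1+\lambda},\qquad \gamma_j=K_j^{-1-2\lambda}.
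\end{gather*}
The symbols $O$, $o$ and $\lesssim$ refer to $\eps\to0$. They are uniform in
$j$ and in the frequencies, but may depend on $m$. Constants written
$C,C_1,C_2$ do \emph{not} depend on $m$.

Fill $[\eps,2\eps]$ with intervals of length $\delta_0$, up to a shorter
remainder, and divide them repeatedly into $m$ equal parts. Let $\Omega_j$ be
the set of midpoints of the intervals of length $\delta_j$. Each
$\omega\in\Omega_j$ has $m$ \emph{children} in $\Omega_{j+1}$.

Let $\ell_j$ be the part of the Fourier series of $\ell$ with $|k|\le K_j$,
and form $w_j$ and $G_j$ from $\ell_j$. Since $\sum|k|^3|\hat\ell(k)|<\infty$,
the first three derivatives of $\ell_j$ are bounded on any strip
$|\Im t|\lesssim\rho_j$, and there $\ell_j(t)=\ell(\Re t)+o(1)$. Define $h_0$
by
\[
  h_0'=c_0\,\ell_0(h_0)^2,\qquad h_0(0)=0,\qquad c_0=\int_0^1\ell_0^{-2}.
\]
It is holomorphic for $|\Im\theta|<2\rho_0$, and $h_0-\id$ is periodic. To a
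frequency with ancestor $\omega_0\in\Omega_0$ we attach the constant
$\mu=c_0\omega_0^3/4$.

For functions of $(\theta,\theta')$, the sign $\equiv$ means equality up to a
\emph{null Lagrangian} $P(\theta')-P(\theta)+\text{const}$, with $P'$
periodic. Affine functions of $\theta'-\theta$ are of this kind. The functions
in such relations are holomorphic, and real for real arguments.

We shall select \emph{good} frequencies $\omega\in\Omega_j$, each with a map
$h_\omega=h_0\circ g_\omega$ on the strip $|\Im\theta|<\rho_j$. Here
$g_\omega-\id$ is periodic, and
\begin{gather}
  |\log g_\omega'|\le\sum_{i<j}K_i^{-\lambda}=o(1),\label{H1}\\
  \mu G_j(h_\omega(\theta),h_\omega(\theta'))
  \equiv\tfrac12(\theta'-\theta-\omega)^2+R(\theta,\theta'),
  \qquad |R|\le\eta\delta_j^2 .\label{H2}
\end{gather}
The second relation is required on
\[
  D_j(\omega)=\{\,|\Im\theta|,|\Im\theta'|<\rho_j,\
                 |\theta'-\theta-\omega|<\delta_j\,\}.
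\]

By \eqref{H1}, $h_\omega'=(c_0+o(1))\,\ell(\Re h_\omega)^2$. So on
$D_j(\omega)$, up to factors $1+o(1)$, one has $t'-t=\omega_0c_0\ell^2$ and
$w_j=2/(\omega_0c_0\ell)$. By \eqref{G12}, the mixed derivative of the left
side of \eqref{H2} is then $-1+o(1)$. That is,
\begin{equation}\label{R12}
  \partial_1\partial_2R=o(1).
\end{equation}

Every $\omega\in\Omega_0$ is good, with $g_\omega=\id$. To see this, put
$u=\ell_0\circ h_0$ and $x=\theta'-\theta$. Taylor expansion at the midpoint
gives
\[
  c_0G_0(h_0(\theta),h_0(\theta'))
  =\frac{(u(\theta)+u(\theta'))^2}{2\int_\theta^{\theta'}u^2}
  =\frac2x+\int_\theta^{\theta'}
    \Bigl(\frac{u''}{2u}-\frac{(u^2)''}{12u^2}\Bigr)+O(\eps^2).
\]
So the left side of \eqref{H2} is $\equiv\omega^3/(2x)+O(\eps^5)$, which is
$\equiv\frac12(x-\omega)^2+o(\delta_0^2)$.

\subsection{A change of coordinates}
In the rest of this section $K,\rho,\delta,N,\gamma$ carry the index $j$. Call
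$\omega'\in\Omega_{j+1}$ \emph{non-resonant} if
\begin{equation}\label{dio}
  \|k\omega'\|\ge\gamma\quad\text{for}\quad 0<|k|\le N .
\end{equation}

This excludes a fraction $O(K^{-\lambda})$ of $\Omega_{j+1}$. Indeed, since
$N\delta\le\gamma$, a failure of \eqref{dio} gives $\|kx\|<2\gamma$ for all
$x$ in the interval of $\omega'$. For $0<k\le1/(4\eps)$ no $x\in[\eps,2\eps]$
has this property. For each larger $k$, the set of such $x$ has measure
$O(\gamma\eps)$. Finally $N\gamma=K^{-\lambda}$.

For non-resonant $\omega'$ write $\nabla f=f(\cdot+\omega')-f$ and
\[
  \mathcal Jf(\theta)=\sum_{0<|k|\le N}
     \frac{\hat f(k)\,e(k\theta)}{e(k\omega')-1}.
\]
The points $k\omega'$, $0\le k\le N$, are $\gamma$-separated modulo $1$. Hence
\begin{equation}\label{count}
  \#\{\,0<|k|\le N: \|k\omega'\|\le\beta\,\}\lesssim\beta/\gamma,\qquad
  \sum_{0<|k|\le N}\|k\omega'\|^{-2}\lesssim\gamma^{-2}.
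\end{equation}
Let $f$ be periodic and holomorphic with $|f|\le1$ for $|\Im\theta|\le\rho/2$.
Parseval's formula, \eqref{count} and $N\rho=K^\lambda$ give, for
$|\Im\theta|\le\rho/4$,
\begin{equation}\label{coh}
  |\mathcal Jf|+\rho\,|(\mathcal Jf)'|\lesssim\gamma^{-1},\qquad
  \nabla\mathcal Jf=f-\hat f(0)+O(K^{-10}).
\end{equation}

\begin{lem}\label{step-lem}
Let $\omega'$ be a non-resonant child of a good $\omega\in\Omega_j$. There is
a real trigonometric polynomial $\phi$ with
\begin{equation}\label{phi}
  \rho^{-1}|\phi|+|\phi'|\lesssim K^{-3\lambda},\qquad
  |\nabla\phi|\le\delta_{j+1}\qquad(|\Im\theta|\le\rho/4),
\end{equation}
such that $h_{\omega'}:=h_\omega\circ(\id+\phi)$ satisfies, on
$D_{j+1}(\omega')$,
\[
  \mu G_j(h_{\omega'}(\theta),h_{\omega'}(\theta'))
  \equiv\tfrac12(\theta'-\theta-\omega')^2+R',\qquad
  |R'|\le\tfrac12\eta\delta_{j+1}^2 .
\]
\end{lem}

\begin{proof}
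Put $y=\theta'-\theta-\omega'$ and $r(\theta,y)=R(\theta,\theta')$. Then
$\frac12(\theta'-\theta-\omega)^2\equiv\frac12y^2$, and $|r|\le\eta\delta^2$
for $|\Im\theta|<3\rho/4$, $|y|<\delta/2$. On the smaller set
$|\Im\theta|\le\rho/2$, $|y|\le\delta/4$, Cauchy's estimate gives
$r_{\theta y}=O(\delta/\rho)=o(1)$. Since
$\partial_1\partial_2R=r_{\theta y}-r_{yy}$, it follows from \eqref{R12} that
$r_{yy}=o(1)$. Thus
\[
  r=r_0(\theta)+r_1(\theta)y+o(\delta^2),\qquad
  |r_0|\le\eta\delta^2,\quad |r_1|\le2\eta\delta .
\]

Let $Z=\mathcal Jr_0$ and $\phi=-\mathcal Jr_1$. As
$\delta/(\gamma\rho)=K^{-3\lambda}$, the estimates \eqref{coh} give
$Z'=o(\delta)$ and \eqref{phi}, with $|\nabla\phi|\le5\eta\delta$. Moreover
$\nabla Z(\theta)\equiv Z(\theta+\omega')-Z(\theta')=o(\delta^2)$. So for
$|\Im\theta|\le\rho/5$ and $|y|\le\delta/4$, the left side of \eqref{H2} is
\[
  \equiv\tfrac12y^2-y\,\nabla\phi(\theta)+o(\delta^2).
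\]

Now substitute $\theta+\phi(\theta)$ and $\theta'+\phi(\theta')$ for $\theta$
and $\theta'$, with $(\theta,\theta')\in D_{j+1}(\omega')$. Then $y$ is
replaced by $y+\nabla\phi(\theta)+o(\delta)$, which has modulus less than
$\delta/4$. By Cauchy's estimate, $\nabla\phi$ changes by $o(\delta)$. The
result is $\frac12y^2-\frac12(\nabla\phi)^2+o(\delta^2)$, and
$\frac12(5\eta\delta)^2=\frac18\eta\delta_{j+1}^2$.
\end{proof}

The new map satisfies \eqref{H1}, with $j+1$ in place of $j$, even for
$|\Im\theta|\le\rho/8$. On the real line put
$T_\omega(t)=h_\omega(h_\omega^{-1}(t)+\omega)$. By \eqref{phi},
\begin{equation}\label{TT}
  |T_{\omega'}-T_\omega|\le C\delta_j .
\end{equation}

\subsection{An averaging estimate}
Suppose that good frequencies have been selected up to stage $j$, each with
the map obtained from its good parent by Lemma~\ref{step-lem}. For a
non-resonant child $\omega'$ of a good $\omega\in\Omega_j$, define the
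seminorm
\[
  \mathcal N_{\omega'}(f)=\sum_{0<|k|\le N}
     \frac{|\widehat{f\circ h_{\omega'}}(k)|}{\|k\omega'\|}.
\]
By \eqref{count}, $\mathcal N_{\omega'}(f)\lesssim\gamma^{-1}\|f\|_2$. The
next result gains almost half a derivative over this bound. In the averages
$\Av$ over a set $\Omega_i$, a frequency counts as zero if it has been
discarded or descends from a discarded one.

\begin{prop}\label{av-prop}
If $m$ is large enough, then every $f$ with spectrum in $K/2\le|k|\le2MK$
satisfies
\[
  \Av_{\omega'\in\Omega_{j+1}}\mathcal N_{\omega'}(f)
  \lesssim\eps^{-1}K^{1/2+2\lambda}\|f\|_2 .
\]
\end{prop}

The proof uses the norms
\[
  \|U\|_{\omega,\beta}^2
  =\sum_k|\hat U(k)|^2\bigl(1+\|k\omega\|/\beta\bigr)^{-2}.
\]
They are stable under maps that nearly commute with the rotation:

\begin{lem}\label{comp-lem}
Let $g$ be the lift of a circle diffeomorphism with $\frac12\le g'\le2$ and
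$|g(\theta+\omega)-g(\theta)-\omega|\le d$. If $U$ has spectrum in $|k|\le L$,
then
\[
  \|U\circ g\|_{\omega,\beta}\le C(1+Ld/\beta)\|U\|_{\omega,\beta}.
\]
\end{lem}

\begin{proof}
Here $\nabla$ refers to $\omega$. Separate the modes with
$\|k\omega\|\le\beta$ from the others. This gives $U=A+\beta^{-1}\nabla B$,
where $\|A\|_2+\|B\|_2\le C\|U\|_{\omega,\beta}$ and $B$ has spectrum in
$|k|\le L$. Then
\[
  U\circ g=A\circ g+\beta^{-1}\nabla(B\circ g)
    +\beta^{-1}\bigl[B(g+\omega)-B(g(\cdot+\omega))\bigr].
\]
The first two terms have $\|\cdot\|_{\omega,\beta}$-norm at most $C\|A\|_2$
and $C\|B\|_2$. The bracket is bounded by
$\int_{-d}^d|B'(g+\omega+x)|\,dx$, whose $L_2$-norm is at most $CLd\|B\|_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{av-prop}]
After splitting $f$ into $O(1)$ pieces, we may assume that $\|f\|_2=1$ and
that the spectrum lies in $L\le|k|\le2L$, where $K/2\le L\le2MK$. Put
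$U_\omega=f\circ h_\omega$. It suffices to prove
\begin{equation}\label{shell}
  \Av_{\omega'\in\Omega_{j+1}}\|U_{\omega'}\|_{\omega',\beta}^2
  \lesssim\eps^{-2}K^\lambda\beta\qquad(\gamma\le\beta\le1).
\end{equation}
Indeed, by \eqref{count} the terms of $\mathcal N_{\omega'}(f)$ with
$\beta\le\|k\omega'\|<2\beta$ add up to
$O((\beta\gamma)^{-1/2}\|U_{\omega'}\|_{\omega',\beta})$, and only $O(\log K)$
dyadic values of $\beta$ occur.

If $K\le\eps^{-3/2}$, then $\eps^{-2}\gamma\ge1$ and \eqref{shell} is trivial.
Otherwise put $\beta_i=L\delta_i$. Let $i_0$ be the first index with
$\beta_i\le1$, and let $i_1$ be the last with $K_i\le K^{1-\lambda}$. Then
$\beta_{i_0}\gtrsim\eps^2$ and $\beta_{i_1}=o(\gamma)$, so
$i_0\le i_1\le j$.

Let $\omega\in\Omega_i$ be good, with $i\le i_1$. On its strip one has
$C^{-1}\le\Im h_\omega/\Im\theta\le C$. In the integrals
$\int_0^1e(lh_\omega(\theta)-k\theta)\,d\theta$, $L\le|l|\le2L$, move the
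contour to one of the lines $\Im\theta=\pm\rho_i/2$. For
$|k|\notin[L/C_1,C_1L]$ this gives the bound $\exp(-(|k|+L)\rho_i/C)$. Since
$L\rho_i\ge K^\lambda/2$,
\begin{equation}\label{loc}
  \|U_\omega-U_\omega^\flat\|_2=O(K^{-10}),
\end{equation}
where $U_\omega^\flat$ is the part of $U_\omega$ with $L/C_1\le|k|\le C_1L$.

Now let $i_0\le i<i_1$, and let $\tilde\omega$ run through the children of
$\omega$. For each good child, Lemma~\ref{comp-lem} and \eqref{phi} give
\[
  \|U_{\tilde\omega}\|_{\tilde\omega,\beta_{i+1}}
  \le C\|U_\omega^\flat\|_{\tilde\omega,\beta_{i+1}}+O(K^{-10}).
\]
For $L/C_1\le|k|\le C_1L$ one also has
\begin{equation}\label{kids}
  \sum_{\tilde\omega}\bigl(1+\|k\tilde\omega\|/\beta_{i+1}\bigr)^{-2}
  \le C\bigl(1+\|k\omega\|/\beta_i\bigr)^{-2}.
\end{equation}
In fact, the numbers $k\tilde\omega$ form a progression with step at least
$\beta_{i+1}/C_1$ and length at most $C_1\beta_i\le C_1$. So the sum is always
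bounded by a constant. If $\|k\omega\|\ge C_1\beta_i$, then
$\|k\tilde\omega\|\ge\|k\omega\|/2$, and the sum is at most
$4m\beta_{i+1}^2/\|k\omega\|^2$. This proves \eqref{kids}.

The numbers $a_i=\Av_{\omega\in\Omega_i}\|U_\omega\|^2_{\omega,\beta_i}$
therefore satisfy
\[
  a_{i+1}\le C_2m^{-1}a_i+O(K^{-20}),\qquad a_{i_0}\le C,
\]
with $C_2\ge1$. Fix $m$ so large that $C_2\le M^\lambda$. Then
\[
  a_i\lesssim C_2^{\,i}\,\beta_i/\beta_{i_0}
     \lesssim\eps^{-2}K^\lambda\beta_i\qquad(i_0\le i\le i_1).
\]

For $\beta\ge\beta_{i_0}$ the estimate \eqref{shell} is trivial. For smaller
$\beta$ choose $i\le i_1$ with $\beta_i\le\beta<m\beta_i$, and let
$\omega\in\Omega_i$ be the ancestor of $\omega'$. Then
$U_{\omega'}=U_\omega\circ g$, where $g=h_\omega^{-1}\circ h_{\omega'}$ has
derivative $1+o(1)$. Summing \eqref{TT} over the generations gives
$g(\theta+\omega')-g(\theta)-\omega'=O(\delta_i)$. Also
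$\|k\omega'\|=\|k\omega\|+O(\beta_i)$ on the spectrum of $U_\omega^\flat$. So
Lemma~\ref{comp-lem} and \eqref{loc} yield
\[
  \|U_{\omega'}\|_{\omega',\beta}
  \lesssim\|U_\omega\|_{\omega,\beta_i}+K^{-10},
\]
and \eqref{shell} follows from the bound on $a_i$.
\end{proof}

\subsection{Proof of Proposition~\ref{kam-prop}}
It remains to pass from $G_j$ to $G_{j+1}$ in Lemma~\ref{step-lem}. Write
$h=h_{\omega'}$, $T=T_{\omega'}$ and $n=\ell_{j+1}-\ell_j$. Then
$\|n\|_2\lesssim K^{-s}$, and for $|\Im t|\lesssim\rho$,
\[
  |n|+\rho\,|\dot n|\lesssim K^{1/2-s}=K^{-3-12\lambda}.
\]
The part of $\mu(G_{j+1}-G_j)$ that is quadratic in $n$ is $O(K^{-6})$. The
linear part is $\mu w_j(t,t')(n(t)+n(t'))$, and its $t'$-derivative is
$o(\delta)$. So on $D_{j+1}(\omega')$,
\[
  \mu(G_{j+1}-G_j)(h(\theta),h(\theta'))=\Delta(\theta)+o(\delta^2),
\]
where $\Delta$ is the linear part at $\theta'=\theta+\omega'$. For real
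$\theta$,
\[
  \Delta(\theta)=(V_+n)(h(\theta))+(V_-n)(h(\theta+\omega')),
\]
with $V_+(t)=\mu w_j(t,Tt)$ and $V_-(t)=\mu w_j(T^{-1}t,t)$.

Both $V_\pm$ have $C^1$-norm $O(\eps)$. Expand them in Fourier series, and use
the trivial bound for $\mathcal N_{\omega'}$ on the part with $|l|>K/2$. This
gives
\[
  \mathcal N_{\omega'}(V_\pm n)\lesssim
  \eps\sum_{|l|\le K/2}\frac{\mathcal N_{\omega'}(e(l\,\cdot)\,n)}{1+|l|}
  +\frac{\|n\|_\infty}{\gamma K}.
\]
The last term is $O(K^{-3-10\lambda})$. By Proposition~\ref{av-prop}, the
first term has average $O(K^{-3-10\lambda}\log K)$. Discard $\omega'$ if that
term exceeds $K^{-3-8\lambda}$. This removes a fraction $O(K^{-\lambda})$ of
$\Omega_{j+1}$. For the remaining frequencies,
\begin{equation}\label{Delta}
  \sum_{0<|k|\le N}\frac{|\hat\Delta(k)|}{\|k\omega'\|}
  \lesssim K^{-3-8\lambda}.
\end{equation}

The function $\Delta$ is holomorphic and $O(K^{-3-12\lambda})$ for
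$|\Im\theta|\le\rho/8$. By \eqref{count}, the sum in \eqref{Delta} with the
weight $e^{2\pi|k|\rho/8}$ inserted is therefore $O(K^{-2-10\lambda})$. Since
$8/M\le\lambda$, H\"older's inequality shows that the sum with the weight
$e^{2\pi|k|\rho_{j+1}}$ is $O(K^{-3-7\lambda})$. So for
$|\Im\theta|<\rho_{j+1}$, the function $Z=\mathcal J\Delta$ satisfies
\[
  |Z'|\lesssim NK^{-3-7\lambda}=o(\delta),\qquad
  \nabla Z=\Delta-\hat\Delta(0)+O(K^{-10}).
\]
Hence $\Delta\equiv Z(\theta+\omega')-Z(\theta')+O(K^{-10})=o(\delta^2)$.
Together with Lemma~\ref{step-lem}, this proves \eqref{H2} at stage $j+1$. The
remaining frequencies are declared good.

The total fraction discarded is $O(\sum_jK_j^{-\lambda})=o(1)$. So outside a
set of measure $o(\eps)$, every $\omega\in[\eps,2\eps]$ is the limit of a
chain of good frequencies $\omega_j\in\Omega_j$. By \eqref{H1} and
\eqref{phi}, the maps $h_{\omega_j}$ converge uniformly on $\R$ to a
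bi-Lipschitz map $h$, with $h'=(c_0+o(1))\,\ell(h)^2$ almost everywhere.

Null Lagrangians do not contribute to the Euler--Lagrange expression, and the
first derivatives of $R$ are $O(\delta_j)$ at $\theta'=\theta+\omega_j$.
Differentiating \eqref{H2} and letting $j\to\infty$ therefore gives
\[
  \partial_2G(h(\theta-\omega),h(\theta))
  +\partial_1G(h(\theta),h(\theta+\omega))=0 .
\]
By \eqref{EL}, the points
$\bigl(h(\theta),w(h(\theta),h(\theta+\omega))\bigr)$ form an invariant curve
with rotation number $\omega$. The formula for $h'$ yields \eqref{adiab}.
\qed

\section{Walls without invariant curves}

In this section $5/2<s<7/2$. Choose $s-\frac12<r_0<r<r_1<3$, and an integer
$d$ with $(r-r_0)d\ge8$.

\subsection{A random wall}
Let $\psi_1,\dots,\psi_{6d}\ge0$ be smooth functions with disjoint supports in
$(0,1)$, each with maximum $1$. A \emph{cell} is an open dyadic interval
$J\subset\T$, and $\psi_k^J$ denotes $\psi_k$ transported affinely to $J$. For
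$j\ge j_0$ and $1\le i\le j$, declare each cell of length $2^{-i}$ to be
\emph{$j$-active} with probability
\[
  \pi_{ij}=\min(1,\,j^2\,2^{j-2i}).
\]
Let $\chi_k\ge0$ be smooth functions such that the sets $\{\chi_k>0\}$ form a
base for the topology of $\T$, and such that $\sum\|\chi_k\|_{H^4}$ is small.
Put
\begin{equation}\label{wall}
  \ell=\ell^*+\sum_k\tau_k\chi_k
   +\sum_{j\ge j_0}2^{-r_0j}\sum_{J\ j\text{-active}}\
    \sum_{k=1}^{6d}\tau_{j,J,k}\,\psi_k^J .
\end{equation}
The heights $\tau$ are uniform in $[0,1]$, and all choices are independent.

Since $r_0>2$, the series always converges in $C^2$. The expected number of
$j$-active cells of length $2^{-i}$ is at most $j^22^{j-i}$. By interpolation
between $L_2$ and $H^4$, their contribution has expected $H^s$-norm at most
\[
  C\,2^{-r_0j}\,j\,2^{(j-i)/2}\,2^{(s-1/2)i}\le Cj\,2^{(s-1/2-r_0)j}.
\]
So the expectation of $\|\ell-\ell^*\|_{H^s}$ can be made arbitrarily small by
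the choice of $j_0$ and the $\chi_k$. To prove Proposition~\ref{des-prop}, it
suffices to show that almost surely no invariant curve lies in
$v\ge10\|\ell\|_{C^1}$.

The minimisers of type $(p,q)$ with $t_0\in[0,1]$ form a compact set. Its
lexicographically first element is called the \emph{principal} minimiser; it
is a Borel function of $\ell$. A configuration \emph{misses} a subset of $\T$
if none of its points lies there modulo $1$.

The three parts of the next lemma adapt, in turn, Ma\~n\'e's generic
uniqueness \cite{Mn}, the sampling argument of Clarkson and Shor \cite{CS},
and the isolation lemma of \cite{MVV}. Each uses that $G$ increases with
$\ell$.

\begin{lem}\label{rand-lem}
Almost surely:
\begin{enumerate}
\item[(a)] For each type, all minimisers occupy the same subset of $\T$.
\end{enumerate}
Moreover, almost surely the following hold for all large $j$ and all types
with $0<p<q\le8^j$.
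\begin{enumerate}
\item[(b)] If $1\le i\le j$ and the principal minimiser misses at least
$2^{2i-j}$ cells of length $2^{-i}$, then it misses a $j$-active cell.
\item[(c)] If it misses a $j$-active cell $J$, then there is a point $t\in J$
with the following property. Every configuration with $t_0=t$, $t_1-t_0\le1$
and at most six points per period in $J$ has excess greater than $2^{-rj}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If this fails, then for some $k$ one minimiser meets $\{\chi_k>0\}$ while
another misses it. With all other variables fixed, this happens for at most
one value of $\tau_k$. For if it happened for two values $\tau'<\tau$, the
minimal action would be the same for both, namely the minimum over the
configurations that miss $\{\chi_k>0\}$. But a minimiser for $\tau$ that meets
this set has strictly smaller action for $\tau'$.

(b) Fix $i$, $j$ and the type; we may assume $\pi=\pi_{ij}<1$. Condition on
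everything except the set $\mathcal S$ of $j$-active cells of length $2^{-i}$.
Let $\Gamma(\mathcal S)$ be the set of cells of that length missed by the
principal minimiser. Activating cells from $\Gamma(\mathcal S)$ leaves its
action unchanged and lowers no other action. So it remains the principal
minimiser, and
\[
  \Gamma(\mathcal S\cup\mathcal S')=\Gamma(\mathcal S)
  \quad\text{for}\quad \mathcal S'\subset\Gamma(\mathcal S).
\]
As $\mathcal S$ runs through the sets with
$\mathcal S\cap\Gamma(\mathcal S)=\emptyset$, the families
$\{\mathcal S\cup\mathcal S':\mathcal S'\subset\Gamma(\mathcal S)\}$ are
therefore disjoint. Such a family has probability
$\mathbb P(\mathcal S)(1-\pi)^{-\#\Gamma(\mathcal S)}$, and these numbers add
up to at most $1$. Hence (b) fails with probability at most
$(1-\pi)^{2^{2i-j}}\le e^{-j^2}$. The sum over $i$, $j$ and the types is
finite, so the Borel--Cantelli lemma applies.

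(c) Fix $j$, $J$ and the type. Condition on $J$ being $j$-active, and on all
other variables except the heights $x_k=\tau_{j,J,k}$. If (c) fails, the
minimal action equals the infimum $A$ over the configurations that miss $J$,
and $A$ does not depend on $x$.

For $k\in I\subset\{1,\dots,6d\}$, let $A_{k,I}$ be the infimum of the action
over the configurations that have $t_0$ at a fixed maximum point of
$\psi_k^J$, have $t_1-t_0\le1$, and miss the supports of the $\psi_l^J$ with
$l\notin I$. This depends only on $(x_l)_{l\in I}$. Because of the term
$G(t_0,t_1)$, it increases with $x_k$ at a rate of at least
$2^{-r_0j}\min\ell^*$. If (c) fails, there are sets $I_k\ni k$ with
$\#I_k\le6$ such that
\begin{equation}\label{tie}
  A\le A_{k,I_k}\le A+2^{-rj},\qquad k=1,\dots,6d .
\end{equation}

Fix one of the finitely many choices of these sets. Pick $k_1,\dots,k_d$
successively, with $k_n\notin I_{k_1}\cup\dots\cup I_{k_{n-1}}$. Condition
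\eqref{tie} for $k_n$ confines $x_{k_n}$ to an interval of length
$C2^{-(r-r_0)j}$, and it does not involve $x_{k_{n+1}},\dots,x_{k_d}$. By
Fubini's theorem, (c) fails with probability at most
$C2^{-(r-r_0)dj}\le C2^{-8j}$. There are at most $2^{6j}$ types and $2^{j+1}$
cells, so the Borel--Cantelli lemma applies again.
\end{proof}

From now on $\ell$ is fixed and has the properties in Lemma~\ref{rand-lem}.
Suppose that it has an invariant curve in $v\ge10\|\ell\|_{C^1}$. Let $T$ be
as in Lemma~\ref{Q-lem}, and let $\omega\in(0,\frac15]$ be its rotation
number. A contradiction will be derived.

\subsection{Rational rotation numbers}
Let $\omega=p_0/q_0$ in lowest terms. The periodic orbits of $T$ are
minimisers by Lemma~\ref{Q-lem}(a), so by Lemma~\ref{rand-lem}(a) there is
only one. Put $U=T^{q_0}-p_0$. Since $T$ permutes the complementary arcs
transitively, $U-\id$ has a constant sign off the periodic orbit. Suppose this
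sign is positive; the other case follows by reversing the inequalities. Fix a
non-periodic point $x$ and put $D=[x,Ux)$. Take $p,q$ with $pq_0-p_0q=1$ and
$q$ large.

A configuration of type $(p,q)$ with $t_{i+1}\ge Tt_i$ for all $i$ has at most
one point per period in $D$. For suppose that $y=t_0$ and $z=t_k-n$ both lie in
$D$, with $0<k<q$ and $n\in\Z$. Then
\[
  T^ky-n\le z<Uy,\qquad T^{q-k}z-(p-n)\le y<Uz .
\]
Comparison of rotation numbers shows that $n-k\omega$ and $p-n-(q-k)\omega$
are non-negative. They are multiples of $1/q_0$ with sum $1/q_0$, so one of
them vanishes. The corresponding map $T^k-n$ or $T^{q-k}-(p-n)$ is then a
positive power of $U$, which contradicts the displayed inequalities.

This applies to the principal minimiser, by Lemma~\ref{Q-lem}(b) and
$p/q>\omega$. It also applies to the periodic orbits of $T+\xi$ with $\xi>0$.
One has $T^qt<t+p$ and $(T+\xi)^{q_0}\ge\id+p_0+\xi$. So for each $t$ there is
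$0<\xi\le C/q$ with $(T+\xi)^qt=t+p$. By Lemma~\ref{Q-lem}(a), the resulting
configuration has excess at most $C'/q$.

Let $j$ be maximal with $2^{-rj}\ge C'/q$. For large $q$ one has $q\le8^j$.
Fix two disjoint cells in $D$. Both are $j$-active when $j$ is large, because
$\pi_{ij}=1$ for $j\ge2i$. The principal minimiser misses one of them, and
this contradicts Lemma~\ref{rand-lem}(c).

\subsection{Irrational rotation numbers}
Let $H$ be Poincar\'e's semi-conjugacy. It is continuous and non-decreasing,
$H-\id$ is periodic, and $H\circ T=H+\omega$. Let $\sigma(I)=|H^{-1}(I)|$,
which is a probability measure on $\T$, and put
\[
  \Phi(N)=\sum_{k=0}^{N-1}
    \sigma\bigl(\bigl[\tfrac kN,\tfrac{k+1}N\bigr)\bigr)^2
  \in[N^{-1},1].
\]
Any family of arcs of length $O(1/N)$ with bounded overlap satisfies
$\sum\sigma(I)^2\le C\Phi(N)$. Together with the Cauchy--Schwarz inequality,
this gives
\begin{equation}\label{mono}
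  \Phi(N')\le C\Phi(N),\qquad N\Phi(N)\le CN'\Phi(N')\qquad(N\le N').
\end{equation}

\begin{lem}\label{key-lem}
If $q<q'$ are consecutive denominators of the convergents of $\omega$, and $q$
is large, then
\begin{equation}\label{key}
  \Phi(q)^{r_1}\le q^{-1}\Phi(qq').
\end{equation}
\end{lem}

\begin{proof}
Let $p/q$ be the convergent and put $\xi=p-q\omega$, so that $|\xi|\le1/q'$.
Call a configuration of type $(p,q)$ \emph{monotone} if the numbers
$H(t_{i+1})-H(t_i)-\omega$ are all $\ge0$ or all $\le0$. Their sum over a
period is $\xi$, so in this case
\[
  |H(t_i)-H(t_0)-ip/q|\le1/q .
\]
Thus a closed arc of length $l/q$ contains at most $l+3$ of the points
$H(t_i)$, $0\le i<q$. An open arc longer than $3/q$ contains at least one.

The principal minimiser is monotone by Lemma~\ref{Q-lem}(b). Let
$g_1,\dots,g_q$ be the lengths of the gaps between its points on $\T$. The set
$H^{-1}[\frac kq,\frac{k+1}q)$ is cut into at most five pieces by these
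points, so
\begin{equation}\label{gaps}
  \Phi(q)\le5\sum g_n^2 .
\end{equation}
The image of a gap under $H$ has length at most $3/q$. Hence every monotone
configuration has at most six points per period in each gap.

Next we construct a monotone configuration of small excess through a given
point $t$. Let $L=\lfloor q/2\rfloor$, and let $a$ be an integer with
$0\le a<L$. Put
\[
  t_i=T^it\quad(0\le i\le a),\qquad t_i=T^{i-q}(t+p)\quad(a+L\le i\le q).
\]
For $a<i<a+L$ choose any $t_i$ with $H(t_i)=H(t)+i\omega+(i-a)\xi/L$. Then
$t_{i+1}=Tt_i$ except for $a\le i<a+L$, and for these $i$,
\[
  |t_{i+1}-Tt_i|\le\sigma(I_{i+1,i-a}),\qquad
  I_{i,k}:=H(t)+i\omega+\tfrac\xi L[k,k+1].
\]
The arcs $I_{i,k}$, with $1\le i\le q$ and $0\le k<L$, have bounded overlap
and length at most $3/(qq')$. Each pair $(i,k)$ occurs for at most one $a$. So
for some $a$,
\[
  \sum_i(t_{i+1}-Tt_i)^2\le L^{-1}\sum_{i,k}\sigma(I_{i,k})^2
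  \le Cq^{-1}\Phi(qq').
\]
For large $q$ the periodic extension of this sequence is thus a monotone
configuration with steps at most $1$. By Lemma~\ref{Q-lem}(a), its excess is
at most $E:=C'q^{-1}\Phi(qq')$, uniformly in $t$.

Let $j$ be maximal with $2^{-rj}\ge E$. Then $j\to\infty$ with $q$, and
$q\le C'/E\le8^j$ for large $q$. By Lemma~\ref{rand-lem}(c), the principal
minimiser misses no $j$-active cell. By part (b), it misses fewer than
$2^{2i-j}$ cells of length $2^{-i}$, for each $i\le j$. A gap with length in
$[2^{1-i},2^{2-i})$ contains such a cell. Hence
\[
  \sum g_n^2\le\sum_{i=1}^j2^{2i-j}\,2^{4-2i}+2^{1-j}=(16j+2)\,2^{-j}.
\]
Since $2^{-r(j+1)}<E$ and $r_1>r$, this and \eqref{gaps} prove \eqref{key}.
\end{proof}

\subsection{Proof of Proposition~\ref{des-prop}}
It remains to see that \eqref{mono} and \eqref{key} are incompatible. Put
$f(N)=-\log\Phi(N)\in[0,\log N]$. For the denominators $q_k$ of $\omega$,
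write $x_k=\log q_k$ and $f_k=f(q_k)$. Define three numbers in $[0,1]$ by
\[
  \alpha=\liminf_{N\to\infty}\frac{f(N)}{\log N},\qquad
  a=\liminf_{k\to\infty}\frac{f_k}{x_k},\qquad
  c=\liminf_{k\to\infty}\frac{f_k}{x_{k+1}} .
\]
Write $f(q_kq_{k+1})=\alpha_k(x_k+x_{k+1})$, so that
$\liminf\alpha_k\ge\alpha$. Then \eqref{key} reads
\begin{equation}\label{key2}
  r_1f_k\ge x_k+f(q_kq_{k+1})=x_k+\alpha_k(x_k+x_{k+1}).
\end{equation}

Three inequalities follow. First, $x_{k+1}\ge x_k$ gives
$r_1a\ge1+2\alpha$. Secondly, $x_k\ge f_k$ and \eqref{mono} give
$3f_k\ge f_k+f_{k+1}-O(1)$. Thirdly,
$3f_k\ge(1+\alpha_k)f_k+\alpha_kx_{k+1}$. Since $r_1<3$, we obtain
\begin{equation}\label{three}
  3a>1+2\alpha,\qquad 2c\ge a,\qquad (2-\alpha)c\ge\alpha .
\end{equation}
In particular $\alpha<1$ and $c>0$.

For $q_k\le N\le q_{k+1}$, the two parts of \eqref{mono} give
\[
  f(N)\ge(c-o(1))\,x_{k+1},\qquad \log N-f(N)\le(1-a+o(1))\,x_{k+1}.
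\]
Along a sequence of $N$ that realises $\alpha$, this yields
$c(1-\alpha)\le(1-a)\alpha$. By \eqref{three}, $1-a<\frac23(1-\alpha)$. So
$c\le\frac23\alpha$, and in particular $\alpha>0$.

The first two inequalities in \eqref{three} now give
$4\alpha\ge6c\ge3a>1+2\alpha$, that is $\alpha>\frac12$. The third gives
$\frac23(2-\alpha)\ge1$, that is $\alpha\le\frac12$. This contradiction
completes the proof. \qed

\section{Proof of the theorem and the corollary}

Let $s>7/2$. By Proposition~\ref{kam-prop} there are invariant curves at
arbitrarily high speeds. The region above such a curve is invariant under $F$
and $F^{-1}$, and no collision changes the speed by more than
$2\|\dot\ell\|_\infty$. So this region cannot be entered from below, and the
speed is bounded on every orbit.

For large $v_0$, choose $\eps$ so that $\frac32\eps\,v_0\ell(t_0)$ equals the
constant in \eqref{adiab}. Proposition~\ref{kam-prop} then gives invariant
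curves on both sides of $(t_0,v_0)$ on which
$v\ell(t)=(1+o(1))\,v_0\ell(t_0)$. The orbit stays between them, and this
proves the first part of Corollary~\ref{cor}.

Now let $X$ be the open set of positive functions in $H^s$, $5/2<s<7/2$, or in
$C^r$, $2\le r<3$. Let $X_k\subset X$ consist of the walls having an invariant
curve with $10\|\ell\|_{C^1}\le\nu\le k$ and Lipschitz constant at most $k$.
By the Arzel\`a--Ascoli theorem, $X_k$ is closed in $X$. The complement of
$\bigcup X_k$ is dense by Proposition~\ref{des-prop}; for $C^r$ one applies it
with $r+\frac12<s<\frac72$. So this complement is residual. By
Lemma~\ref{esc-lem}, each of its elements has an orbit with $v_n\to\infty$.
\qed

\section{Concluding remarks}

The borderline space $H^{7/2}$ is not decided here, since both proofs use a
small power of the frequency as a margin. In the H\"older scale the results
give boundedness for $r>7/2$ and generic acceleration for $2\le r<3$. The
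range $3\le r\le7/2$ remains open. It comes from the sparseness of the bumps
in \eqref{wall}, which gains half a derivative in $H^s$ but nothing in $C^r$.

\end{document}
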